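\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cH}{\mathcal H}

\title{The spectral transform for quantum Toda lattices\\
and a proof of the thermodynamic Bethe ansatz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the thermodynamic limit of the quantum Toda lattice and of the relativistic Toda lattice quantized on the integers. For the quantum Toda lattice we prove that the free energy, at every temperature and pressure, is given by the Yang--Yang equation predicted by Sutherland's asymptotic Bethe ansatz. We deduce an integral equation for the ground state energy. For the relativistic lattice we prove the Yang--Yang equation for every generalized Gibbs ensemble with a continuous potential, and we find the limiting distribution of the rapidities. The proof uses no Bethe ansatz. We place the open lattice in a weak uniform field. The spectral transform then turns the partition function into the integral of a Cauchy determinant with a mean field weight, whose asymptotics can be computed. The free energy is recovered by differentiation with respect to the pressure.
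\end{abstract}

\section{Introduction}

The relativistic Toda lattice (RTL) of Ruijsenaars \cite{Rui} is the chain of $N$ particles with positions $x_j$, gaps $r_j=x_j-x_{j+1}$ and Hamiltonian
\begin{equation}\label{classical}
\sum_{j=1}^N e^{p_j}h(r_{j-1})h(r_j),\qquad h(r)=\sqrt{1+ge^{-r}},
\end{equation}
where $r_0=r_N=\infty$. It contains the ordinary Toda lattice as a limit. Both lattices are solved by a spectral transform. For the Toda lattice this is due to Moser \cite{Moser}. For the RTL it is due to Coussement, Kuijlaars and Van Assche \cite{CKV}, who used Laurent orthogonal polynomials and solved one flow for each function of the eigenvalues. These papers describe a fixed number of particles, which eventually move apart. If the particles are held together by a pressure and $N\to\infty$, one arrives at the thermodynamics of the lattice. We solve this problem in the quantum case, again by means of a spectral transform.

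We consider two models. The first, to which we refer as (T), is the quantum Toda lattice
\begin{equation}\label{HT}
H_N=-\frac12\sum_{j=1}^N\frac{\partial^2}{\partial x_j^2}+\sum_{j=1}^{N-1}e^{-r_j}\qquad\text{on }L^2(\R^N).
\end{equation}
The second, (R), is the quantization of \eqref{classical} with $g=-1$ and imaginary momenta, in which the positions are restricted to a lattice \cite{GLO,vD}. Fix $0<q<1$ and let $X_N=\{x\in\Z^N:x_1\ge\cdots\ge x_N\}$. Then \eqref{classical} becomes
\begin{equation}\label{HR}
I_N=\sum_{j=1}^N\sqrt{1-q^{r_j}}\;S_j\sqrt{1-q^{r_{j-1}}}\qquad\text{on }\ell^2(X_N),
\end{equation}
where $S_j$ moves particle $j$ one step to the right.

In both models the spectral transform diagonalizes $N$ commuting conserved quantities. Their joint spectrum consists of unordered $N$-tuples of rapidities $\Lambda_1,\ldots,\Lambda_N\in\G$, where $\G=\R$ for (T) and $\G=\R/2\pi\Z$ for (R). We have $H_N=\frac12\sum\Lambda_j^2$ and $I_N=\sum e^{i\Lambda_j}$.

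Both models are invariant under a common translation of all particles. We therefore use the trace per unit length,
\[
\tau(X)=\int X(x,x)\big|_{x_N=0}\,dr_1\cdots dr_{N-1}=\frac1{2\pi}\int_\G\Tr X_p\,dp .
\]
Here $X_p$ is the part of a translation invariant operator $X$ with total momentum $p$, and in case (R) the integral over the gaps is a sum. The partition function is
\begin{equation}\label{Z}
Z_N(\theta)=\tau\exp\Bigl(-\sum_{j=1}^NV(\Lambda_j)-\theta(x_1-x_N)\Bigr),\qquad\theta>0 .
\end{equation}
Throughout the paper $V(\la)=\beta\la^2/2$ in case (T), so that \eqref{Z} describes the lattice at inverse temperature $\beta>0$ and pressure $P=\theta/\beta$. In case (R), $V$ is an arbitrary real continuous function on $\G$. The thermal state then has $V(\la)=-\beta\cos\la$, and the other choices are the generalized Gibbs ensembles.

In 1978 Sutherland \cite{Suth} proposed that the quantum Toda lattice at positive density is governed by its two-body scattering shift alone. This is the asymptotic Bethe ansatz. Combined with the method of Yang and Yang \cite{YY}, it leads to the following prediction; see \cite{Mert,Opper,HM} and \cite[Section 11]{SpohnH}. Put
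\begin{equation}\label{T}
T(\la)=2\operatorname{Re}\frac{\Gamma'}{\Gamma}(1+i\la)\quad\text{for (T)},\qquad
T(\la)=1-2\sum_{n\ge1}\frac{q^n\cos n\la}{1-q^n}\quad\text{for (R)} .
\end{equation}
Determine a function $\ve$ on $\G$ and a number $\mu=\mu(\theta)$ from the Yang--Yang equation
\begin{equation}\label{YY}
\ve=V-\mu-T*\rho,\qquad\rho=\frac1{2\pi}\log(1+e^{-\ve}),\qquad\int_\G\rho\,d\la=\theta .
\end{equation}
Then one expects that
\begin{equation}\label{main}
\lim_{N\to\infty}\frac1N\log Z_N(\theta)=-\mu(\theta).
\end{equation}
Our main result is that \eqref{YY} has a unique solution and that \eqref{main} holds, in both models and for all values of the parameters (Lemma \ref{lemYY} and Theorems \ref{thmT} and \ref{thmR}).

We know of no earlier proof of \eqref{main}. The eigenfunctions of (T) are not finite sums of plane waves. The exact quantization conditions of the periodic lattice \cite{PG,NS,KT} differ from Sutherland's Bethe equations, and the accuracy of the latter has been studied on physical grounds in \cite{SidSh}. Rigorous thermodynamics is available for some models that have an exact Bethe ansatz, namely the delta Bose gas \cite{DLP} and the XXZ chain at high temperature \cite{GGKS}. Model (R), written in the gaps, is the $q$-boson chain. It has a Bethe ansatz with one rapidity for each boson \cite{BBP}, whereas \eqref{YY} involves one rapidity for each particle of the RTL.

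The closest earlier work concerns the classical Toda lattice. Spohn \cite{SpohnG} derived the classical analogue of \eqref{main} by letting the pressure grow linearly along the lattice, which reduces the problem to the tridiagonal ensembles of Dumitriu and Edelman \cite{DE}. This was made rigorous by Guionnet and Memin \cite{GM}; see \cite{GGKL,AN} for recent developments. We borrow the linear pressure profile from Spohn. Define
\begin{equation}\label{B}
B_N(\theta)=\tau\bigl(e^{-\sum_jV(\Lambda_j)}e^{-sD}\bigr),\qquad
s=\frac\theta N,\qquad D=\sum_{j=1}^N(x_j-x_N)=\sum_{j=1}^{N-1}jr_j .
\end{equation}
We call this the barometric partition function, since it describes a column of particles in a uniform field. The place of the tridiagonal ensembles is taken by an integral of Stade \cite{Stade} for Whittaker functions and by the Cauchy identity for $q$-Whittaker polynomials.

In Section \ref{s2} we use the spectral transform to write $B_N$ as an integral over the rapidities. The integrand is a Cauchy determinant, which accounts for the Fermi statistics in \eqref{YY}, times a weight that contains $T$. A similar mechanism produces the dilogarithm in the limit of instanton integrals studied by Nekrasov and Shatashvili \cite{NS}. In Section \ref{s3} we find the asymptotics of the integral. In Section \ref{s4} we show that $N^{-1}\log B_N$ tends to the average of the free energy over the pressures along the column. This gives \eqref{main}, and in case (R) also the distribution of the rapidities. Section \ref{s5} treats the periodic Toda lattice at fixed density and the ground state energy.

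We do not treat the quantization of \eqref{classical} with $g>0$, whose spectral transform is given in \cite{KLS,SS}. In case (T) we prove \eqref{main} for thermal states only.

\section{The spectral transform and the barometric partition function}\label{s2}

We write $\la_{jk}=\la_j-\la_k$. The letters $C$ and $c$ denote positive constants that do not depend on $N$.

\subsection{The nonrelativistic lattice}

Let $\Psi_\la(x)$, $\la\in\R^N$, be the $GL_N$ Whittaker function, normalized as in \cite[Section 4.1]{BC}. We use three known facts. First, the map $u\mapsto\int u(x)\overline{\Psi_\la(x)}\,dx$ is unitary from $L^2(\R^N)$ onto the symmetric functions in $L^2(\R^N,m\,d\la)$, where
\[
m(\la)=\frac1{(2\pi)^NN!}\prod_{j\ne k}\frac1{\Gamma(i\la_{jk})},
\]
and it turns $H_N$ into multiplication by $\frac12\sum\la_j^2$ \cite{STS,Koz,Wal}. Second, $|\Psi_\la(x)|$ depends only on the gaps. Third, Stade's identity \cite{Stade,OSZ} gives, for $s>0$,
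\begin{equation}\label{stade}
\int_{\R^N}\exp\Bigl(-e^{-x_N}-s\sum_jx_j\Bigr)|\Psi_\la(x)|^2\,dx=\prod_{j,k=1}^N\Gamma(s+i\la_{jk}).
\end{equation}

For a symmetric function $F$ we write $F(\Lambda)$ for the operator that the transform turns into multiplication by $F$. For $F=e^{-\sum V(\la_j)}$, its kernel on the diagonal is $\int F|\Psi_\la(x)|^2m\,d\la$. In \eqref{stade} we have $\sum x_j=D+Nx_N$, and the integral over $x_N$ equals $\Gamma(Ns)$. Hence
\begin{equation}\label{BT}
B_N(\theta)=\frac1{\Gamma(\theta)}\int_{\R^N}e^{-\sum V(\la_j)}\prod_{j,k=1}^N\Gamma(s+i\la_{jk})\,m(\la)\,d\la .
\end{equation}

\subsection{The relativistic lattice}

Let $P_x(z)$ be the Macdonald polynomial in $z_1,\ldots,z_N$ with parameters $(q,0)$. We extend it to all $x\in X_N$ by $P_{x+(1,\ldots,1)}=z_1\cdots z_NP_x$, and we put $z_j=e^{i\la_j}$. We use the following facts from \cite[Chapter VI]{Mac}; see also \cite[Section 3.1]{BC}. The $P_x$ form an orthogonal basis of the symmetric functions in $L^2(\G^N,m\,d\la)$, where now
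\begin{equation}\label{norm}
m(\la)=\frac1{(2\pi)^NN!}\prod_{j\ne k}(z_j\bar z_k;q)_\infty,\qquad
\|P_x\|^2=\prod_{j=1}^{N-1}\frac{(q;q)_{r_j}}{(q;q)_\infty}.
\end{equation}
The elementary symmetric functions act by the Pieri rule
\begin{equation}\label{pieri}
e_n(z)P_x=\sum_{|J|=n}\ \prod_{j\in J,\ j-1\notin J}(1-q^{r_{j-1}})\,P_{x+1_J},
\end{equation}
where $J\subset\{1,\ldots,N\}$ and $q^{r_0}=0$. Finally, for $0<u<1$ we have the Cauchy identity
\begin{equation}\label{cauchy}
\sum_{x\in X_N,\ x_N\ge0}\frac{u^{x_1+\cdots+x_N}|P_x(z)|^2}{(q;q)_{x_N}\prod_{j<N}(q;q)_{r_j}}
=\prod_{j,k=1}^N\frac1{(uz_j\bar z_k;q)_\infty}.
\end{equation}

The spectral transform sends the basis vector $\delta_x$ to $P_x/\|P_x\|$. By \eqref{norm} and \eqref{pieri} it turns $I_N$ into multiplication by $\sum z_j$. Take $u=e^{-s}$ in \eqref{cauchy}. The sum over $x_N$ at fixed gaps equals $1/(u^N;q)_\infty$, so that
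\begin{equation}\label{BR}
B_N(\theta)=(e^{-\theta};q)_\infty(q;q)_\infty^{N-1}\int_{\G^N}e^{-\sum V(\la_j)}\prod_{j,k=1}^N\frac1{(uz_j\bar z_k;q)_\infty}\,m(\la)\,d\la .
\end{equation}

\subsection{A Cauchy determinant}

Put
\[
k_s(\la)=\frac1{2\pi(s+i\la)}\quad\text{for (T)},\qquad
k_s(\la)=\frac1{2\pi(1-e^{-s-i\la})}\quad\text{for (R)} .
\]
Convolution with $k_s$ is the Fourier multiplier $e^{-sy}1_{y\ge0}$, with $y\in\R$ or $y\in\Z$. In particular the determinant in the next theorem is nonnegative.

\begin{theorem}\label{thmdet}
In both models, for fixed $\theta$ and $s=\theta/N$,
\begin{equation}\label{det}
B_N(\theta)=\frac{e^{O(1)}}{N!}\int_{\G^N}\det\bigl[k_s(\la_{jk})\bigr]_{j,k=1}^N
\exp\Bigl(-\sum_jV(\la_j)+\frac s2\sum_{j,k}T(\la_{jk})\Bigr)d\la .
\end{equation}
\end{theorem}

\begin{proof}
In case (T), Cauchy's formula reads
\[
\det\bigl[(s+i\la_{jk})^{-1}\bigr]=\prod_{j<k}\la_{jk}^2\prod_{j,k}(s+i\la_{jk})^{-1}.
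\]
Since $\Gamma(1+z)=z\Gamma(z)$, it gives
\[
\prod_{j,k}\Gamma(s+i\la_{jk})\,m(\la)=\frac1{N!}\det[k_s(\la_{jk})]\prod_{j,k}\left|\frac{\Gamma(1+s+i\la_{jk})}{\Gamma(1+i\la_{jk})}\right| .
\]
The second derivative of $\log\Gamma$ is bounded on $\operatorname{Re}z\ge1$. So the logarithm of each factor in the last product is $\frac s2T(\la_{jk})+O(s^2)$, uniformly in $\la$. As $N^2s^2=\theta^2$, we obtain \eqref{det} from \eqref{BT}.

In case (R), Cauchy's formula reads
\[
\det\bigl[(1-uz_j\bar z_k)^{-1}\bigr]=u^{N(N-1)/2}\prod_{j\ne k}(1-z_j\bar z_k)\prod_{j,k}(1-uz_j\bar z_k)^{-1}.
\]
Thus \eqref{BR} becomes
\[
B_N(\theta)=\frac{(e^{-\theta};q)_\infty}{(q;q)_\infty}\,\frac{e^{sN(N-1)/2}}{N!}\int_{\G^N}e^{-\sum V(\la_j)}\det[k_s(\la_{jk})]\prod_{j,k}\frac{(qz_j\bar z_k;q)_\infty}{(quz_j\bar z_k;q)_\infty}\,d\la .
\]
The logarithm of the last product is
\[
-\sum_{j,k}\sum_{n\ge1}\frac{1-e^{-ns}}n\,\frac{q^n\cos n\la_{jk}}{1-q^n}
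=\frac s2\sum_{j,k}\bigl(T(\la_{jk})-1\bigr)+O(N^2s^2),
\]
and \eqref{det} follows.
\end{proof}

\section{The Yang--Yang equation and the asymptotics of the integral}\label{s3}

\subsection{The Yang--Yang equation}

In case (R) we write $|\la|$ for the distance from $\la$ to $0$. In both cases $T$ is even, Lipschitz and $O(\log(2+|\la|))$. For signed measures with a finite first moment we put
\[
\langle\eta,T\eta'\rangle=\iint T(\la-\la')\,d\eta(\la)\,d\eta'(\la').
\]
Then
\begin{equation}\label{neg}
\langle\eta,T\eta\rangle\le0\qquad\text{if $\eta$ is real and has total mass zero.}
\end{equation}
For (R) this is clear from \eqref{T}. For (T) it follows from the formula
\[
T(\la)=T(0)+2\int_0^\infty\frac{1-\cos\la t}{e^t-1}\,dt .
\]

We also need the convex functions
\[
\Phi(a)=\frac1{2\pi}\int_{-\infty}^a\log(1+e^t)\,dt,\qquad
\sigma(\rho)=\int_0^\rho\log(e^{2\pi t}-1)\,dt .
\]
Their derivatives are inverse to each other, and
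\begin{equation}\label{young}
a\rho\le\sigma(\rho)+\Phi(a),\qquad\text{with equality only if }\rho=\Phi'(a).
\end{equation}
Note also that $\pi\rho^2-C\le\sigma(\rho)\le\pi\rho^2$.

Let $\mathcal A_\theta$ be the set of nonnegative $\rho\in L^2(\G)$ with $\int\rho=\theta$ and $\int|\la|^2\rho<\infty$. On this set we define
\[
\cY[\rho]=-\int V\rho+\frac12\langle\rho,T\rho\rangle-\int\sigma(\rho).
\]

\begin{lemma}\label{lemYY}
For each $\theta>0$, equation \eqref{YY} has exactly one solution $(\ve,\mu)$ with $\int|\la|^2\rho<\infty$. The function $\rho$ is the unique maximizer of $\cY$ on $\mathcal A_\theta$, and the maximum is
\begin{equation}\label{Ymax}
Y(\theta)=\int\Phi(-\ve)-\mu\theta-\frac12\langle\rho,T\rho\rangle .
\end{equation}
If $Y$ is differentiable at $\theta$, then $Y'(\theta)=-\mu(\theta)$.
\end{lemma}

\begin{proof}
Use $\sigma(\rho)\ge\pi\rho^2-C$ on the set $\{\rho\ge1\}$, which has measure at most $\theta$. On its complement use \eqref{young} with $a=-|\la|$. This shows that $\cY$ is finite on $\mathcal A_\theta$ and that
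\[
\cY[\rho]\le C-c\int|\la|^2\rho-c\int\rho^2 .
\]
So a maximizing sequence has a subsequence that converges weakly in $L^2$, with convergence of the mass and of $\int|\la|\rho$. Along this subsequence $\langle\rho,T\rho\rangle$ converges and $\int V\rho$ is lower semicontinuous. So is $\int\sigma(\rho)$, because $\sigma(\rho)+|\la|\rho+\Phi(-|\la|)$ is nonnegative and convex in $\rho$. Hence there is a maximizer $\rho$.

Put $a=\mu-V+T*\rho$, where $\mu$ is chosen so that $\tilde\rho=\Phi'(a)$ has mass $\theta$. In case (T) we have $a\le C-c\la^2$. Thus $\tilde\rho\in\mathcal A_\theta$ in both cases. By the convexity of $\sigma$, for small $t>0$,
\[
0\ge\cY[\rho+t(\tilde\rho-\rho)]-\cY[\rho]\ge t\int\bigl(\sigma(\rho)+\Phi(a)-a\rho\bigr)+O(t^2).
\]
By \eqref{young} we get $\rho=\Phi'(a)$. This is \eqref{YY} with $\ve=-a$.

Conversely, take any solution of \eqref{YY} with $\int|\la|^2\rho<\infty$, and put $a=-\ve$. Then $\rho\in\mathcal A_\theta$. For $\tilde\rho\in\mathcal A_\theta$ we apply \eqref{neg} to $\tilde\rho-\rho$ and then use \eqref{young}:
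\[
\cY[\tilde\rho]\le\int\bigl((a-\mu)\tilde\rho-\sigma(\tilde\rho)\bigr)-\frac12\langle\rho,T\rho\rangle
\le\int\Phi(a)-\mu\theta-\frac12\langle\rho,T\rho\rangle .
\]
Equality holds throughout if and only if $\tilde\rho=\rho$. This proves uniqueness and \eqref{Ymax}.

Finally, $\cY[t\rho]\le Y(t\theta)$, with equality at $t=1$. The left-hand side is differentiable at $t=1$, since $|\sigma'(t\rho)-\sigma'(\rho)|\le C(1+\rho)$ for $t$ near $1$. Its derivative there is $\int(-V+T*\rho-\sigma'(\rho))\rho=-\mu\theta$. This gives the last statement.
\end{proof}

\subsection{The determinantal part}

Let $a$ be a real continuous function on $\G$. In case (T) assume that $a\le C-c\la^2$. Let $K_a$ be the nonnegative operator on $L^2(\G)$ with kernel
\[
e^{a(\la)/2}k_s(\la-\la')e^{a(\la')/2}.
\]
We need a limit theorem of Szeg\H o type. The argument is standard and short, so we give it.

\begin{lemma}\label{szego}
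As $s\to0$,
\[
s\log\det(1+K_a)\to\int\Phi(a),\qquad s\Tr K_a(1+K_a)^{-1}\to\int\Phi'(a).
\]
\end{lemma}

\begin{proof}
Let $\mathsf W$ be multiplication by $w=e^a$, and let $\mathsf C$ be convolution with $k_s$. Then $0\le\mathsf C\le1$, the power $\mathsf C^n$ is convolution with $k_{ns}$, and $\mathsf{WC}$ is of trace class \cite[Theorem 4.5]{Simon}. The function $|k_s|^2$ is a Poisson kernel times a constant of order $1/s$. For the Hilbert--Schmidt norms we therefore have $\|\mathsf{WC}\|_2^2=O(1/s)$ and
\[
\|[\mathsf W,\mathsf C]\|_2^2=\iint|w(\la)-w(\la')|^2|k_s(\la-\la')|^2\,d\la\,d\la'=o(1/s).
\]

For $n\ge2$ we pass from $(\mathsf{WC})^n$ to $\mathsf W^n\mathsf C^n$ by interchanging adjacent factors. Each step changes the trace by $\pm\Tr([\mathsf W,\mathsf C]X)$, where $X$ is a product that contains both $\mathsf W$ and $\mathsf C$. Thus $\|X\|_2=O(s^{-1/2})$, and the change is $o(1/s)$. So for every $n\ge1$,
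\[
s\Tr K_a^n=s\,k_{ns}(0)\int w^n+o(1)\to\frac1{2\pi n}\int w^n .
\]
In other words, the limit
\[
s\Tr\phi(K_a)\to\frac1{2\pi}\int_\G\int_0^\infty\phi\bigl(w(\la)e^{-t}\bigr)\,dt\,d\la
\]
holds for $\phi(x)=x^n$. Since $0\le K_a\le\max w$ and $s\Tr K_a$ is bounded, it extends to every $\phi$ for which $\phi(x)/x$ is continuous on $[0,\infty)$. Take $\phi(x)=\log(1+x)$ and $\phi(x)=x/(1+x)$.
\end{proof}

From now on $s=\theta/N$ and $a=-\ve$, where $\ve$ solves \eqref{YY}. Put
\[
J_n=\frac1{n!}\int_{\G^n}\det[k_s(\la_{jk})]_{j,k=1}^n\prod_{j=1}^ne^{a(\la_j)}\,d\la .
\]
For $n=N$, the normalized integrand defines a probability measure $\mathbb P_N$ on $\G^N$. The random measure $\nu=s\sum_j\delta_{\la_j}$ has mass $\theta$.

\begin{lemma}\label{canon}
We have $s\log J_N\to\int\Phi(a)$. If $\varphi$ is continuous and $O(1+|\la|)$, then $\int\varphi\,d\nu\to\int\varphi\rho$ in probability under $\mathbb P_N$.
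\end{lemma}

\begin{proof}
By Fredholm's formula, $J_n$ is the $n$th elementary symmetric function of the eigenvalues of $K_a$. Thus $\sum_ne^{tn}J_n=\det(1+K_{a+t})$, and the sequence $J_n$ is log-concave by Newton's inequalities. The inequality $J_N\le\det(1+K_a)$ and Lemma \ref{szego} give the upper bound.

For fixed $t$, the numbers $e^{tn}J_n/\det(1+K_{a+t})$ form the law of a sum of independent Bernoulli variables. Its mean is $M_t=\Tr K_{a+t}(1+K_{a+t})^{-1}$, and its variance is at most $M_t$. By Lemma \ref{szego}, $sM_t$ tends to $\theta_t=\int\Phi'(a+t)$. This is a continuous and strictly increasing function of $t$, and $\theta_0=\theta$. By Chebyshev's inequality some integer $n_t=M_t+O(\sqrt N)$ has probability at least $c/\sqrt N$. Hence
\[
s\log J_{n_t}\to\int\Phi(a+t)-t\theta_t .
\]
For $t>0$ and large $N$ we have $n_{-t}<N<n_t$, and so $J_N\ge\min(J_{n_{-t}},J_{n_t})$. Letting $t\to0$ gives the lower bound.

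For the second statement, the expectation of $\exp(ts^{-1}\int\varphi\,d\nu)$ is at most $\det(1+K_{a+t\varphi})/J_N$. The logarithm of this bound, multiplied by $s$, tends to
\[
\int\Phi(a+t\varphi)-\int\Phi(a)=t\int\varphi\rho+o(t),\qquad t\to0 .
\]
Now apply Markov's inequality with small $t$ of either sign.
\end{proof}

\subsection{The barometric free energy}

\begin{theorem}\label{thmB}
In both models, $\displaystyle\lim_{N\to\infty}\frac1N\log B_N(\theta)=\frac{Y(\theta)}\theta$ for every $\theta>0$.
\end{theorem}

\begin{proof}
Put $Q=\langle\nu-\rho,T(\nu-\rho)\rangle$. Since $a=\mu-V+T*\rho$, the exponent in \eqref{det} is
\[
-\sum_jV(\la_j)+\frac1{2s}\langle\nu,T\nu\rangle
=\sum_ja(\la_j)-\mu N-\frac1{2s}\langle\rho,T\rho\rangle+\frac Q{2s}.
\]
With $\E_N$ the expectation under $\mathbb P_N$, Theorem \ref{thmdet} gives
\[
s\log B_N=s\log J_N-\mu\theta-\frac12\langle\rho,T\rho\rangle+s\log\E_Ne^{Q/2s}+O(s).
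\]
We have $Q\le0$ by \eqref{neg}. By Lemma \ref{canon}, $\nu$ tends weakly to $\rho$ in probability, and its first moment is bounded in probability. Since $T$ is continuous and of logarithmic growth, $Q\to0$ in probability. Hence $s\log\E_Ne^{Q/2s}\to0$. Lemma \ref{canon} and \eqref{Ymax} now show that $s\log B_N\to Y(\theta)$.
\end{proof}

\section{The thermodynamic limit}\label{s4}

For each model we will prove that $f(\theta)=\lim N^{-1}\log Z_N(\theta)$ exists and is continuous on $(0,\infty)$, and that
\begin{equation}\label{avg}
\lim_{N\to\infty}\frac1N\log B_N(\theta)=\frac1\theta\int_0^\theta f(t)\,dt .
\end{equation}
By Theorem \ref{thmB} we then have $Y(\theta)=\int_0^\theta f$. So $Y$ is differentiable, and Lemma \ref{lemYY} gives $f=Y'=-\mu$, which is \eqref{main}.

There are two points to deal with in \eqref{avg}. The pressure varies along the lattice, and the two exponentials in \eqref{B} do not commute.

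\subsection{The nonrelativistic lattice}\label{s41}

Let $\xi_1,\ldots,\xi_N$ be independent Brownian bridges on $[0,\beta]$, each with its time average subtracted. Put
\[
E(\xi,\xi')=\log\Bigl(\frac1\beta\int_0^\beta e^{\xi'(t)-\xi(t)}dt\Bigr),\qquad E_j=E(\xi_j,\xi_{j+1}).
\]
The variables $E_j$ are integrable, and they are nonnegative by Jensen's inequality.

In the Feynman--Kac formula we write the closed path of particle $j$ as $\bar x_j+\xi_j(t)$, and we integrate over the averaged gaps $\bar r_j=\bar x_j-\bar x_{j+1}$. Since
\[
\int_\R\exp\bigl(-\beta e^{E-\bar r}-\theta\bar r\bigr)d\bar r=\gamma(\theta)e^{-\theta E},\qquad\gamma(\theta)=\Gamma(\theta)\beta^{-\theta},
\]
we obtain
\begin{align}
Z_N(\theta)&=(2\pi\beta)^{-N/2}\gamma(\theta)^{N-1}\,\E\exp\Bigl(-\theta\sum_{j<N}E_j\Bigr),\label{FKZ}\\
B_N(\theta)&=(2\pi\beta)^{-N/2}\prod_{j<N}\gamma(js)\;\E\exp\Bigl(-\sum_{j<N}jsE_j-G\Bigr).\label{FKB}
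\end{align}
The term $G=s\sum_j(\xi_j(0)-\xi_N(0))$ appears because $D$ is evaluated at time $0$. It is a centred Gaussian variable whose variance is bounded in $N$.

Let $\mathsf M_\theta$ be the integral operator with kernel $e^{-\theta E(\xi,\xi')}$ on $L^2$ of the law of $\xi_1$. The kernel takes values in $(0,1]$, so $\mathsf M_\theta$ is a Hilbert--Schmidt operator. We apply Jentzsch's theorem \cite[Section V.6]{Sch}. It says that the spectral radius $\kappa(\theta)>0$ is a simple eigenvalue, with strictly positive left and right eigenfunctions, and that all other eigenvalues have smaller modulus. Thus $\kappa^{-n}\mathsf M_\theta^n$ converges in norm to a rank one operator with a strictly positive kernel.

The function $\kappa$ is nonincreasing. It is real analytic for $\theta>0$ by perturbation theory, and Jensen's inequality gives $-C\theta\le\log\kappa(\theta)\le0$. The expectation in \eqref{FKZ} is $\langle1,\mathsf M_\theta^{N-1}1\rangle$. So the free energy exists, and
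\begin{equation}\label{fT}
f(\theta)=-\tfrac12\log(2\pi\beta)+\log\gamma(\theta)+\log\kappa(\theta).
\end{equation}

\begin{theorem}\label{thmT}
For the quantum Toda lattice \eqref{HT} and all $\beta,\theta>0$,
\[
\lim_{N\to\infty}\frac1N\log\tau\,e^{-\beta H_N-\theta(x_1-x_N)}=-\mu(\theta),
\]
where $\mu$ is given by \eqref{YY} with $V(\la)=\beta\la^2/2$ and $T(\la)=2\operatorname{Re}(\Gamma'/\Gamma)(1+i\la)$.
\end{theorem}

\begin{proof}
It remains to prove \eqref{avg}. Put $F=\exp(-\sum_{j<N}jsE_j)$. Fix an integer $l$, and round each coefficient $js$ down, or each one up, to a multiple of $\theta/l$. Since $E_j\ge0$, this gives an upper, or a lower, bound for $\E F$. Each bound has the form
\[
\langle1,\mathsf M_{t_1}^{n_1}\cdots\mathsf M_{t_l}^{n_l}1\rangle,\qquad n_i=N/l+O(1).
\]
As $N\to\infty$, this is asymptotic to $\prod_i\kappa(t_i)^{n_i}$ times a positive constant. Letting $l\to\infty$, we find
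\begin{equation}\label{EF}
\frac1N\log\E F\to\frac1\theta\int_0^\theta\log\kappa(t)\,dt .
\end{equation}

We have $F\le1$, and every exponential moment of $G$ is bounded in $N$. For $0<\eta<1$, H\"older's inequality therefore gives
\[
\E Fe^{-G}\le C_\eta(\E F)^{1-\eta},\qquad\E F\le C_\eta(\E Fe^{-G})^{1-\eta}.
\]
Letting $\eta\to0$, we see that \eqref{EF} also holds for $\E Fe^{-G}$. Finally, $N^{-1}\sum_{j<N}\log\gamma(js)$ tends to $\theta^{-1}\int_0^\theta\log\gamma$, because $\log\gamma$ has only a logarithmic singularity at $0$. Now \eqref{avg} follows from \eqref{FKB} and \eqref{fT}.
\end{proof}

\subsection{The relativistic lattice}

In case (R) we work directly with the operator $\cH=\sum_jV(\Lambda_j)$. We first verify that it is local. By a weighted shift we mean an operator of the form $\delta_x\mapsto w(x)\delta_{x+\alpha}$.

\begin{lemma}\label{local}
Let $V$ be a trigonometric polynomial of degree $d$. Then $\cH$ is a sum of $O(N)$ uniformly bounded weighted shifts. Each of them belongs to an interval of at most $d+1$ consecutive particles. It moves only these particles, by at most $d$ steps, and its weight depends only on the gaps adjacent to them. Apart from $O(1)$ terms at the two ends of the lattice, the terms are the translates of a finite list that does not depend on $N$.
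\end{lemma}

\begin{proof}
By linearity and by taking adjoints, it suffices to treat the power sum $\pi_n=\sum z_j^n$ with $n\ge1$. Put $y_j=q^{r_j}$. In the basis $P_x$, formula \eqref{pieri} writes $e_n$ as
\[
\sum_{|J|=n}S_J\prod_{j\in J,\ j-1\notin J}(1-y_{j-1}),\qquad S_J=\prod_{j\in J}S_j .
\]
We view these expressions as elements of the algebra generated by the $q$-commuting symbols $S_j$ and $y_j$. They commute in that algebra, since an element that annihilates all basis vectors with large gaps is zero. By Newton's formulas, $\pi_n$ is a linear combination of monomials $S^\alpha y^\omega$ with $|\alpha|=n$ and $|\omega|\le n$.

Setting $y_j=0$ is an algebra homomorphism. It maps $\sum_ne_nt^n$ to the product of the two commuting generating functions for the particles $1,\ldots,j$ and $j+1,\ldots,N$. So it maps $\pi_n$ to the sum of the power sums of these two shorter lattices. Hence a monomial of $\pi_n$ that does not contain $y_j$ lies entirely on one side of the $j$th gap.

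It follows that the smallest interval of particles that carries a monomial has at most $n$ interior gaps. It also follows that the coefficient of the monomial is the same as in the lattice formed by this interval alone.

Passing to the orthonormal basis multiplies the matrix element from $x\in X_N$ to $x+\alpha\in X_N$ by $\|P_{x+\alpha}\|/\|P_x\|$. By \eqref{norm}, this factor is bounded and depends only on the gaps adjacent to the particles that move. The condition $x+\alpha\in X_N$ involves only the same gaps.
\end{proof}

\begin{lemma}\label{avgR}
In case (R), $f$ exists and is continuous, and \eqref{avg} holds.
\end{lemma}

\begin{proof}
Changing $V$ by at most $\delta$ changes $N^{-1}\log Z_N$ and $N^{-1}\log B_N$ by at most $\delta$. So we may assume that $V$ is a trigonometric polynomial.

At fixed total momentum $p$, the operator $\cH_p$ acts on $\ell^2(\Z_{\ge0}^{N-1})$, with one tensor factor for each gap. Only the $O(1)$ terms that move particle $N$ depend on $p$. All estimates below are uniform in $p$. We use that $\Tr e^{-X}$ is decreasing in $X$, so that a perturbation of norm $\delta$ changes its logarithm by at most $\delta$.

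By Lemma \ref{local}, removing all terms that cross a given cut, or that touch an end, changes the logarithm of the trace by $O(1)$. Hence $\log Z_N$ is additive in $N$ up to a bounded error, and $f$ exists. It is convex and therefore continuous. Comparison with $\cH=0$ gives $|f(\theta)+\log(1-e^{-\theta})|\le C$, so $f$ is integrable at $0$.

Put $A=sD=\sum_jjs\,r_j$, and cut the lattice into $l$ blocks of nearly equal length. On each block except the first, we bound $js$ from above and below by constants that differ by $\theta/l$. On the first block we remove $\cH$ at a cost $O(N/l)$. What remains of this block contributes $-\sum_{j\le N/l}\log(1-e^{-js})=O(Nl^{-1}\log l)$. Letting $N\to\infty$ and then $l\to\infty$ gives
\begin{equation}\label{ramp}
\frac1N\log\tau\,e^{-\cH-A}\to\frac1\theta\int_0^\theta f(t)\,dt .
\end{equation}

The Golden--Thompson inequality gives $\tau e^{-\cH-A}\le\tau(e^{-\cH}e^{-A})=B_N$. For the converse, put
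\[
R(t)=e^{tA}\cH e^{-tA}-\cH,\qquad0\le t\le1 .
\]
A term of $\cH$ changes $A$ by $O(1/N)$ if it does not move particle $N$, and by $O(1)$ if it does. Hence $\|R(t)\|\le C$. The function $W(t)=e^{-t\cH}e^{-tA}$ solves $W'=-W(L+R(t))$ with $L=\cH+A$. Therefore
\[
W(1)=\sum_{n\ge0}(-1)^n\int_{0<t_1<\cdots<t_n<1}e^{-t_1L}R(t_1)e^{-(t_2-t_1)L}\cdots R(t_n)e^{-(1-t_n)L}\,dt .
\]
By H\"older's inequality for Schatten norms, at fixed $p$ the integrand has trace norm at most $C^n\Tr e^{-L_p}$. Thus $B_N\le e^C\tau e^{-\cH-A}$. Together with \eqref{ramp} this proves \eqref{avg}.
\end{proof}

We write $\langle\,\cdot\,\rangle_N$ for the expectation in the state whose partition function is \eqref{Z}.

\begin{theorem}\label{thmR}
For the relativistic lattice \eqref{HR}, formula \eqref{main} holds for all $0<q<1$, all $\theta>0$ and all real continuous $V$. Moreover, the linear equation
\begin{equ�ation*}
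\end{equation*}
\begin{equation}\label{root}
2\pi(1+e^{\ve})\varrho=\ell+T*\varrho,\qquad\int\varrho=1,
\end{equation}
has a unique solution $(\varrho,\ell)\in C(\G)\times\R$, and for every real continuous $\varphi$,
\[
\lim_{N\to\infty}\frac1N\Bigl\langle\sum_j\varphi(\Lambda_j)\Bigr\rangle_N=\int\varphi\varrho,\qquad
\lim_{N\to\infty}\frac1N\langle x_1-x_N\rangle_N=\ell .
\]
\end{theorem}

\begin{proof}
Formula \eqref{main} follows from Lemma \ref{avgR}. Write \eqref{YY} as
\[
\sigma'(\rho)-T*\rho-\mu=-V,\qquad\int\rho=\theta,
\]
and note that $\sigma''(\rho)=2\pi(1+e^\ve)$. The derivative of the left-hand sides with respect to $(\rho,\mu)\in C(\G)\times\R$ is
\[
(\eta,\zeta)\mapsto\Bigl(\sigma''(\rho)\eta-T*\eta-\zeta,\ \int\eta\Bigr).
\]
This is an invertible operator plus a compact one. If $(\eta,\zeta)$ lies in its kernel, then $\int\sigma''(\rho)\eta^2=\langle\eta,T\eta\rangle\le0$, so that $\eta=0$ and $\zeta=0$. The derivative is therefore invertible.

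By the implicit function theorem, $(\rho,\mu)$ depends smoothly on $(\theta,V)$, and $\partial_\theta(\rho,\mu)$ is the unique solution $(\varrho,\ell)$ of \eqref{root}. The derivative $(\eta,\zeta)$ with respect to $V$ in the direction $\varphi$ satisfies
\[
\sigma''(\rho)\eta-T*\eta-\zeta=-\varphi,\qquad\int\eta=0 .
\]
Integrating the first equation against $\varrho$ and using \eqref{root}, we get $\zeta=\int\varphi\varrho$. The functions $N^{-1}\log Z_N$ are convex in $(\theta,V)$ and converge to the differentiable function $-\mu$. So their directional derivatives converge, which gives the two limits.
\end{proof}

\subsection{Example}

As a check, take model (R) with $V(\la)=-\beta\cos\la$, and put $u=e^{-\theta}$. For $\beta=0$ the solution of \eqref{YY} is $\rho=\theta/2\pi$, $\mu=\log(1-u)$. This agrees with the fact that the gaps are then independent geometric variables. Linearizing \eqref{YY} gives
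\[
\rho(\la)=\frac\theta{2\pi}+\beta\,\frac{(1-u)(1-q)}{2\pi(1-qu)}\cos\la+O(\beta^2).
\]
From $\partial_\beta Y=\int\rho\cos\la$ and $-\mu=\partial_\theta Y$ we obtain
\[
-\mu=-\log(1-u)+\frac{\beta^2}4\,\frac{u(1-q)^2}{(1-qu)^2}+O(\beta^3).
\]
Second order perturbation theory for $\frac12(I_N+I_N^*)$ gives the term $\frac{\beta^2}4\E(1-q^r)\,\E(1-q^{r+1})$, where $r$ has the law $(1-u)u^r$. The two expectations are $u(1-q)/(1-qu)$ and $(1-q)/(1-qu)$, so the results agree.

\section{The periodic Toda lattice and the ground state}\label{s5}

In this section we consider model (T) only. We first fix the length instead of the pressure. The periodic lattice of length $L\in\R$ has the Hamiltonian
\[
H_{N,L}=H_N+e^{-(L+x_N-x_1)} .
\]

\begin{theorem}\label{thmper}
For all $\beta>0$ and $\ell\in\R$,
\[
\lim_{N\to\infty}\frac1N\log\tau\,e^{-\beta H_{N,N\ell}}=\min_{\theta>0}\bigl(\theta\ell-\mu(\theta)\bigr).
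\]
\end{theorem}

\begin{proof}
The function $z_N(L)=\tau e^{-\beta H_{N,L}}$ is nondecreasing in $L$. The computation that led to \eqref{FKZ}, now with $N$ gaps whose sum is $L$, gives
\begin{equation}\label{laplace}
\int_\R z_N(L)e^{-\theta L}dL=(2\pi\beta)^{-N/2}\gamma(\theta)^N\Tr\mathsf M_\theta^N=e^{Nf(\theta)+o(N)} .
\end{equation}
The integral is at least $z_N(N\ell)e^{-\theta N\ell}/\theta$. Since $f=-\mu$, this proves the upper bound.

The function $f$ is convex and differentiable. By \eqref{fT}, $f(\theta)\to\infty$ as $\theta\to0$, and $f(\theta)/\theta\to\infty$ as $\theta\to\infty$. So the minimum in the theorem is attained, and for $0<\delta<1$ we can choose $\theta$ with $-f'(\theta)=\ell-\delta$. This $\theta$ stays bounded as $\delta\to0$.

Apply \eqref{laplace} at points near $\theta$ and use Markov's inequality. It shows that for large $N$ at least half of the integral comes from $N(\ell-2\delta)\le L\le N\ell$. By monotonicity,
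\[
\liminf_{N\to\infty}\frac1N\log z_N(N\ell)\ge f(\theta)+\theta\ell-2\delta\theta .
\]
Now let $\delta\to0$.
\end{proof}

Next we let the temperature go to zero. For $P>0$, let $\mathcal E_N(P)$ be the bottom of the spectrum of $H_N+P(x_1-x_N)$.

\begin{theorem}\label{thmgs}
The limit $e(P)=\lim\mathcal E_N(P)/N$ exists. It is the unique number $e$ for which the equation
\begin{equation}\label{gs}
2\pi\rho(\la)=\max\Bigl(0,\ e-\frac{\la^2}2+(T*\rho)(\la)\Bigr),\qquad\int\rho=P,
\end{equation}
has a solution with compact support. This solution is unique, and its support is an interval $[-b,b]$.
\end{theorem}

\begin{proof}
Let $\hat H$ be the part of $H_N+P(x_1-x_N)$ with total momentum zero. Its lowest eigenvalue is $\mathcal E_N$. The centre of mass separates, so that $Z_N(\beta P)=(N/2\pi\beta)^{1/2}\Tr e^{-\beta\hat H}$. Let $g_\beta=\mu/\beta$, where $\mu$ is taken at inverse temperature $\beta$ and $\theta=\beta P$. For $\beta>1$,
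\[
e^{-\beta\mathcal E_N}\le\Tr e^{-\beta\hat H}\le e^{-(\beta-1)\mathcal E_N}\Tr e^{-\hat H}.
\]
Theorem \ref{thmT} then gives
\[
g_\beta\le\liminf\frac{\mathcal E_N}N\le\limsup\frac{\mathcal E_N}N\le g_\beta+\frac{g_\beta-g_1}{\beta-1}.
\]
So $g_1\le g_\beta\le2g_2-g_1$. Letting $\beta\to\infty$, we conclude that $e(P)$ exists and equals $\lim g_\beta$.

Let $\beta\rho_\beta$ be the density in \eqref{YY}. Then $\int\rho_\beta=P$ and
\begin{equation}\label{scaled}
2\pi\rho_\beta=\beta^{-1}\log(1+e^{\beta v_\beta}),\qquad v_\beta=g_\beta-\frac{\la^2}2+T*\rho_\beta .
\end{equation}
Put $M=\int\log(1+|\la|)\rho_\beta$. The logarithmic growth of $T$ gives $v_\beta\le C(1+M)-\la^2/4$, with $C$ independent of $\beta\ge1$. Also $2\pi\rho_\beta\le e^{v_\beta}$ wherever $v_\beta\le0$. Hence $\rho_\beta\le e^{-\la^2/8}$ for $\la^2\ge8C(1+M)$, and
\[
M\le P\log\bigl(1+\sqrt{8C(1+M)}\bigr)+C' .
\]
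So $M$ is bounded, and the $\rho_\beta$ have a common Gaussian bound. The functions $T*\rho_\beta$ are uniformly Lipschitz. Along a subsequence we may therefore pass to the limit in \eqref{scaled}. This gives a solution of \eqref{gs} with $e=e(P)$ and with compact support.

For uniqueness we repeat the argument of Lemma \ref{lemYY} with $\sigma(\rho)=\pi\rho^2$ and $\Phi(a)=\max(a,0)^2/4\pi$. It shows that any such solution is the unique minimizer of
\[
\frac12\int\la^2\rho+\pi\int\rho^2-\frac12\langle\rho,T\rho\rangle
\]
on $\mathcal A_P$. Equation \eqref{gs} then determines $e$.

Finally, $T(\la)=T(0)+2\sum_{n\ge1}\la^2/(n(n^2+\la^2))$ increases with $|\la|$. By the Riesz rearrangement inequality, symmetric decreasing rearrangement does not increase the functional. So $\rho$ is even and nonincreasing on $(0,\infty)$, and its support is an interval.
\end{proof}

\begin{remark}
On its support, $\rho$ solves the linear equation $2\pi\rho-T*\rho=e-\la^2/2$ with $\rho(\pm b)=0$. This is the dressed energy equation of the asymptotic Bethe ansatz \cite{Suth,Mert}. The normalization in \eqref{HT} is no restriction. A Toda lattice with any mass, Planck constant, coupling and interaction range is brought to this form by rescaling length and energy and adding a constant to all gaps. Theorems \ref{thmT}, \ref{thmper} and \ref{thmgs} therefore cover all values of these constants.
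\end{remark}

\end{document}
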